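\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\HH}{\mathbb H}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\cD}{\overline{\mathcal D}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[High order Sobolev inequalities on the Heisenberg group]{Symmetry of extremals for high order Sobolev inequalities on the Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be the sub-Laplacian of the Heisenberg group $\HH^n$ and $Q=2n+2$. For every $n\geq1$ and every real $1<s<Q/2$, we prove that all extremals of the Folland--Stein inequality
\[
S\|u\|_{\frac{2Q}{Q-2s}}^2\leq \|(-L)^{s/2}u\|_2^2
\]
are, up to a left translation and a constant factor, strictly decreasing functions of $|z|$ and $|t|$. More generally, a positive finite energy solution of the Euler--Lagrange equation with Morse index $k\leq n$ is radial in $n-k+1$ complex variables.
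\end{abstract}
\maketitle

\section{Introduction}

We study the symmetry of positive solutions of high order equations on the Heisenberg group $\HH^n=\C^n\times\R$. The group law is $(a,\tau)(z,t)=(a+z,\tau+t+2\im\bar a\cdot z)$, the gauge of $x=(z,t)$ is $|x|=(|z|^4+t^2)^{1/4}$, and $Q=2n+2$. The sub-Laplacian is
\[
L=\frac12\sum_{j=1}^n(Z_j\bar Z_j+\bar Z_jZ_j),\qquad Z_j=\partial_{z_j}-i\bar z_j\partial_t .
\]
For $0<s<Q/2$, let $\dot S^s$ be the completion of $C_c^\infty(\HH^n)$ in the norm $\|(-L)^{s/2}u\|_2$. The Sobolev inequality of Folland and Stein \cite{FS,Fo} reads
\begin{equation}\label{sob}
S\|u\|_{p+1}^2\leq\|(-L)^{s/2}u\|_2^2,\qquad u\in\dot S^s,\qquad p=\frac{Q+2s}{Q-2s},
\end{equation}
where $S>0$ is the best constant. A suitable multiple of an extremal solves
\begin{equation}\label{EL}
(-L)^su=u^p,\quad u>0\quad\text{in }\HH^n.
\end{equation}

For $s=1$ the extremals were found by Jerison and Lee \cite{JL}. Up to a left translation they are \emph{cylindrical}, that is, they depend only on $|z|$ and $t$. Frank and Lieb \cite{FL} solved the corresponding problem for the conformally covariant operators of all orders. Both proofs rest on conformal invariance, which $(-L)^s$ loses as soon as $s\neq1$; see the discussion in \cite{GLV}. In Euclidean space one would then obtain symmetry by rearrangement or by moving planes. On $\HH^n$ the moving plane method has been applied to solutions which are assumed to be cylindrical \cite{BP}, and partial symmetry is likewise a hypothesis in \cite{GV}. For second order equations there has been recent progress: ground states on groups of high dimension are treated in \cite{A}, and the cylindrical symmetry of singular solutions of the CR Yamabe equation is proved in \cite{B,C}.

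For high order equations, the existence of subcritical ground states and their relation to best constants are studied in \cite{RTY}. To our knowledge, the symmetry of the extremals of \eqref{sob} has remained open for $s>1$, even for the inequality $S\|u\|^2_{2Q/(Q-4)}\leq\|Lu\|_2^2$. We prove it for all these orders and in all dimensions.

\begin{theorem}\label{thm1}
Let $n\geq1$ and $1<s<Q/2$. Then \eqref{sob} has extremals. After a left translation and multiplication by a constant, every extremal $u$ solves \eqref{EL} and has the following properties.
\begin{itemize}
\item[(1)] $u$ depends only on $|z|$ and $|t|$, and is strictly decreasing in each of them.
\item[(2)] Every real solution $\varphi\in\dot S^s$ of $(-L)^s\varphi=pu^{p-1}\varphi$ is the sum of an infinitesimal left translation of $u$ and a function of $|z|$ and $|t|$.
\end{itemize}
\end{theorem}

Thus $S$ is the best constant of a problem in two variables, for the operator $Y(\partial_Y^2+\partial_t^2)+n\partial_Y$, $Y=|z|^2$. We do not compute $S$ or prove uniqueness in this class, and our argument does not cover $s<1$.

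Minimality enters only through the Morse index, and the power may be replaced by a convex function $f$ with
\begin{equation}\label{f}
f\in C^1[0,\infty)\cap C^2(0,\infty),\quad f(0)=0,\quad f''>0,\quad f'(\xi)=O(\xi^{p-1})\ \text{ as }\xi\to0 .
\end{equation}
Put $K=(-L)^{-s}=\frac1{\Gamma(s)}\int_0^\infty r^{s-1}e^{rL}dr$ and consider continuous solutions of
\begin{equation}\label{eq}
u=Kf(u),\qquad 0<u\leq C(1+|x|)^{2s-Q}.
\end{equation}
By Lemma \ref{decay}, these include all solutions of \eqref{EL} in $\dot S^s$. The Morse index of $u$ is the largest dimension of a subspace of $\dot S^s$ on which
\[
\mathcal Q(\varphi)=\|(-L)^{s/2}\varphi\|_2^2-\int_{\HH^n}f'(u)|\varphi|^2dx
\]
is negative definite. Since $\mathcal Q$ is a real form, this number is the same over $\R$ and over $\C$.

\begin{theorem}\label{thm2}
Let $1<s<Q/2$, let $f$ satisfy \eqref{f}, and let $u$ be a solution of \eqref{eq} with Morse index $k\leq n$. Then $k\geq1$. Write $z=(z',z'')\in\C^{k-1}\times\C^{n-k+1}$. After a left translation and a unitary rotation, $u$ depends only on $(z',|z''|,t)$ and is strictly decreasing in $|z''|$. If $k=1$, the translation can be chosen so that $u$ is also even in $t$ and strictly decreasing in $|t|$.
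\end{theorem}

In Euclidean domains, symmetry is deduced from convexity and a bound on the Morse index by means of reflections \cite{PW}. We use instead an extension to $\D=\HH^n\times(0,\infty)$. The coordinates $z$ and
\[
w=y+|z|^2+it,\qquad (z,t,y)\in\D,
\]
identify $\D$ with the Siegel domain $\{\re w>|z|^2\}\subset\C^{n+1}$. Set $\rho=|w|^{1/2}$ and
\[
A_k=L+y(\partial_y^2+\partial_t^2)+k\partial_y,\qquad B=A_1+i\partial_t .
\]
The operators $A_k$ are those of the CR extension problem \cite{FGMT}. For $k=1,2$ we handle them by regarding $y$ as the squared length of additional variables, as Huang and Li \cite{HL} do for powers of $y\partial_y^2+a\partial_y+\Delta_x$. The equation itself is extended with $k=0$.

\begin{theorem}\label{thm3}
Let $1<s<Q/2$, let $f$ satisfy \eqref{f}, and let $u$ solve \eqref{eq}. Then there is a function $U\in C^1(\cD)$, plurisubharmonic in $\D$, which solves $(-A_0)^sU=f(U)$ in the integral form \eqref{ext} and satisfies
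\[
U|_{y=0}=u,\qquad 0<U\leq C(1+\rho)^{2s-Q},\qquad \partial_yU<0 .
\]
The derivatives $Z_jU$, $\partial_tU$, $\partial_yU$ are bounded.
\end{theorem}

Extensions to the Siegel domain are also used for the second order equation in \cite{B,C}, and potentials on $\HH^{n+2}$, which enter our construction, appear in \cite{B}.

If $U$ depends only on $w$, then $u$ is cylindrical. So we have to show that the $n+1$ holomorphic derivatives of $U$ are linearly dependent. All of them solve one linear equation. Let $V=f'(U)$, and let $\mathcal N$ be the complex vector space of the functions $\Phi\in C(\cD)$ such that $\Phi=O(1+\rho)$ and
\begin{equation}\label{lin}
\Phi=\frac1{\Gamma(s)}\int_0^\infty r^{s-1}e^{rB}(V\Phi)\,dr .
\end{equation}
The main step of the paper is the following inequality.

\begin{theorem}\label{thm4}
In the setting of Theorem \ref{thm3}, let $\Phi\in\mathcal N$ and $\sigma_0=(V\Phi)|_{y=0}$. Then
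\begin{equation}\label{main}
\int_{\HH^n}\bar\sigma_0\,K\sigma_0\,dx\geq\int_{\HH^n}V|\Phi|^2dx+\int_{\D}|\partial_yV|\,|\Phi|^2dx\,dy .
\end{equation}
Consequently $\dim_\C\mathcal N$ is at most the Morse index of $u$.
\end{theorem}

This is an inequality of Rellich type with the multiplier $\partial_y$. Compare the use of a monotone potential for the fractional Laplacian in \cite{FLS}.

Section 2 contains the commutation relations and kernel estimates. Theorem \ref{thm3} is proved in Section 3 and Theorem \ref{thm4} in Section 4. In Section 5 we deduce Theorems \ref{thm2} and \ref{thm1}. The existence and decay of extremals are shown in the Appendix.

\section{Preliminary results}

From now on $1<s<Q/2$. Left translation by $(a,\tau)$ fixes $y$ and is the holomorphic map
\begin{equation}\label{trans}
(z,w)\mapsto(z+a,\ w+2\bar a\cdot z+|a|^2+i\tau).
\end{equation}
The coordinate fields $\partial/\partial z_j$ and $2\,\partial/\partial w$ of $\C^{n+1}$ become, in the variables $(z,t,y)$,
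\[
D_j=\partial_{z_j}-\bar z_j\partial_y,\qquad D_0=\partial_y-i\partial_t .
\]
Thus $Z_j=D_j+\bar z_jD_0$ and $B=A_0+\bar D_0$. The letter $D$ always denotes a combination $\sum_{j=0}^nv_jD_j$ with constant complex coefficients. A smooth real function $G$ is plurisubharmonic if and only if $\bar DDG\geq0$ for all $D$.

\begin{lemma}\label{comm}
We have $DA_0=BD$ and $\bar DDA_0=A_2\bar DD$. If $G$ is smooth and plurisubharmonic, then $n\partial_yG\leq A_0G$.
\end{lemma}

\begin{proof}
Inserting $Z_j=D_j+\bar z_jD_0$ and $\partial_y^2+\partial_t^2=D_0\bar D_0$, we find
\begin{equation}\label{Ak}
A_k=\sum_{j=1}^n\big(D_j\bar D_j+z_jD_j\bar D_0+\bar z_j\bar D_jD_0\big)+(\re w)D_0\bar D_0+(n+k)\partial_y .
\end{equation}
Since $Dz_j=v_j$, $D\bar z_j=0$ and $D\re w=v_0$, we get $[D,A_k]=\bar D_0D$. By conjugation $[\bar D,A_k]=D_0\bar D$. As $D_0+\bar D_0=2\partial_y$, the two identities follow. By \eqref{Ak}, $A_0G-n\partial_yG$ equals
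\[
yD_0\bar D_0G+\sum_j(D_j+c_jD_0)(\bar D_j+\bar c_j\bar D_0)G,
\]
with the constants $c_j$ set equal to $\bar z_j$ after differentiation. Every term is nonnegative.
\end{proof}

The heat kernel of $\HH^m$ is $h^m_r(|z|^2,t)$, where
\begin{equation}\label{heat}
h_r^m(Y,t)=\frac1{2\pi}\int_\R e^{i\lambda t}\Big(\frac{\lambda}{\pi\sinh r\lambda}\Big)^me^{-Y\lambda\coth r\lambda}\,d\lambda ;
\end{equation}
see \cite{Ga}. This is a positive Schwartz function on $\{Y\geq0\}$. From the formula,
\begin{equation}\label{hsub}
(\partial_Y^2+\partial_t^2)h_r^n=\pi^2h_r^{n+2}>0 .
\end{equation}
By scaling, $K$ is convolution with a positive kernel bounded by $C|x|^{2s-Q}$. It maps $L^{q_1}$ to $L^{q_2}$ when $1<q_1<q_2<\infty$ and $1/q_1-1/q_2=2s/Q$, see \cite{Fo}.

For $k=1,2$ we identify a function on $\cD$ with a function of $X=(z,\zeta,t)\in\HH^{n+k}$, $\zeta\in\C^k$, by setting $y=|\zeta|^2$. Then $\rho=|X|$, the Haar measure is a multiple of $y^{k-1}dx\,dy$, and $A_k$ is the sub-Laplacian of $\HH^{n+k}$. A smooth function which is radial in $\zeta$ is smooth in $y$ up to $y=0$, and its $y$-derivatives of order $j$ are controlled by $\zeta$-derivatives of order $2j$, see \cite{Wh}. We need two instances. Let $T_j=Z_j+\bar Z_j$. Restricting such a function $G$ to integral curves of $T_{n+k}$ gives
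\begin{equation}\label{dy}
\begin{aligned}
\|\partial_yG\|_\infty&\leq\tfrac12\|T_{n+1}^2G\|_\infty &&(k=1),\\
\partial_yG&=\tfrac12T_{n+2}^2G\ \text{ at }\zeta=(\sqrt y,0)\quad&&(k=2).
\end{aligned}
\end{equation}

The operator $e^{rB}$ is convolution on $\HH^{n+1}$ with the kernel obtained from \eqref{heat}, $m=n+1$, by inserting the factor $e^{-r\lambda}$. Since $n+1\geq2$, these kernels are the dilates of a Schwartz function of integral one. Hence, with $d=Q+2$,
\begin{equation}\label{Best}
\|e^{rB}\sigma\|_\infty+r\|\partial_ye^{rB}\sigma\|_\infty\leq C\min\big(\|\sigma\|_\infty,\ r^{-d/2}\|\sigma\|_1\big),
\end{equation}
and the integral in \eqref{lin} is dominated by the convolution of $|V\Phi|$ with $C|X|^{2s-d}$. On a Heisenberg group of any homogeneous dimension $d>2s$, a dyadic decomposition gives
\begin{equation}\label{conv}
\int|X'^{-1}X|^{2s-d}(1+|X'|)^{-\nu}dX'\leq C(1+|X|)^{2s-\min(\nu,d)},\qquad \nu>2s,\ \nu\neq d .
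\end{equation}

We shall use uniqueness for the Cauchy problem in the following form. Let $M=B$ on $\HH^{n+1}$ or $M=A_2$ on $\HH^{n+2}$. Suppose that $g_r$ is a smooth solution of $\partial_rg_r=Mg_r$, that all its derivatives have polynomial growth locally uniformly in $r>0$, and that $g_r\to g$ in $\mathcal S'$ as $r\to0$. Then $g_r=e^{rM}g$. Indeed, the pairing of $e^{(r-\theta)M}g_\theta$ with a Schwartz function does not depend on $\theta\in(0,r)$.

There is no group behind $A_0$, so we define its heat flow directly. For $F$ bounded and continuous on $\cD$, let $P_rF=P_r'F+P_r''F$, where
\[
P_r'F(x,y)=\int_{\HH^n}h_r(x'^{-1}x,y)F(x',0)\,dx',\qquad P_r''F=y\,e^{rA_2}(F/y),
\]
and $h_r(z,t,y)=h_r^n(|z|^2+y,t)$. Note that $1/y=|\zeta|^{-2}$ is locally integrable on $\C^2$. Both parts preserve positivity and commute with left translations and unitary rotations. On $\{y=0\}$ we have $P_rF=e^{rL}F(\cdot,0)$.

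\begin{lemma}\label{Pest}
The function $P_rF$ is smooth on $\cD$, its derivatives have polynomial growth locally uniformly in $r>0$, and $\partial_rP_rF=A_0P_rF$. As $r\to0$, $P_rF\to F$ boundedly and pointwise on $\cD$. For $0\leq\kappa<Q$,
\begin{equation}\label{Pbound}
|P_rF|+r^{1/2}|Z_jP_rF|+r|\partial_tP_rF|+r|\partial_yP_rF|\leq Cr^{-\kappa/2}\|\rho^\kappa F\|_\infty ,
\end{equation}
and the same bound holds for $P_r'F$.
\end{lemma}

\begin{proof}
By scaling, we may assume in \eqref{Pbound} that $r=1$ and $|F|\leq\rho^{-\kappa}$. For $P_1'F$ the bound holds because $h_1^n$ is a Schwartz function and $|x|^{-\kappa}\in L^1+L^\infty$. Let $G=e^{A_2}(F/y)$ and let $\mathcal Y$ be a left invariant differential operator on $\HH^{n+2}$. Since $1+|\zeta|^2\leq2(1+|\zeta'|^2)(1+|X'^{-1}X|^2)$, we have for every $N$
\[
(1+y)|\mathcal YG(X)|\leq C_N\int_{\HH^{n+2}}\frac{(1+|\zeta'|^{-2})|X'|^{-\kappa}}{(1+|X'^{-1}X|)^N}\,dX' .
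\]
As $\kappa+2<Q+4$, the integrals of the numerator over unit balls are uniformly bounded. So the right side is bounded for large $N$. With \eqref{dy}, this proves \eqref{Pbound}, the smoothness and the growth statement.

On functions of $w$ alone, $A_0$ acts as $Y(\partial_Y^2+\partial_t^2)+n\partial_Y$ with $Y=\re w$, so $\partial_rh_r=A_0h_r$. Moreover $A_0(yG)=yA_2G$. This gives the equation. If $y>0$, then $P_r''F\to F$, while $P_r'F\to0$ because $\int h_r(x,y)dx=e^{-y/r}$. If $y=0$, then $e^{rL}F(\cdot,0)\to F(\cdot,0)$.
\end{proof}

\section{The plurisubharmonic extension}

We first pass from Lemma \ref{comm} to the heat flows. Let $C_0(\cD)$ denote the continuous functions which tend to zero as $\rho\to\infty$. Functions in $C_c^\infty(\cD)$ need not vanish on $\{y=0\}$.

\begin{lemma}\label{inter}
\begin{itemize}
\item[(1)] If $F\in C^1(\cD)$ is bounded and $DF$ has polynomial growth, then $DP_rF=e^{rB}DF$.
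\item[(2)] If $F\in C_c^\infty(\cD)$, then $\bar DDP_rF=e^{rA_2}\bar DDF$.
\item[(3)] If $0\leq F\in C_0(\cD)$ is plurisubharmonic in $\D$, then so is $P_rF$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $G_r=P_rF$. By Lemmas \ref{comm} and \ref{Pest}, $DG_r$ is a smooth solution of $\partial_rg=Bg$ on $\HH^{n+1}$, and $\bar DDG_r$ is a smooth solution of $\partial_rg=A_2g$ on $\HH^{n+2}$. For a Schwartz function $\psi$ which is radial in $\zeta$, integration by parts gives
\begin{align*}
\int_\D(DG_r)\,\psi&=-\int_\D G_r\,D\psi-\int_{\HH^n}(Dy)\,G_r\psi,\\
\int_\D(\bar DDG_r)\,y\psi&=\int_\D G_r\,D\bar D(y\psi)+\int_{\HH^n}|Dy|^2G_r\psi .
\end{align*}
The right sides contain no derivatives of $G_r$, so they converge to the same expressions for $F$ as $r\to0$. Hence $DG_r\to DF$ in $\mathcal S'(\HH^{n+1})$ in case (1), and $\bar DDG_r\to\bar DDF$ in $\mathcal S'(\HH^{n+2})$ in case (2). Uniqueness for the Cauchy problem proves (1) and (2).

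For (3), the function $(F(z,w+\varepsilon)-\varepsilon)_+$ is plurisubharmonic in $\{y>-\varepsilon\}$ and has bounded support. Mollifying it in $\C^{n+1}$, we see that $F$ is a uniform limit of plurisubharmonic functions in $C_c^\infty(\cD)$. For these the claim follows from (2) and the positivity of $e^{rA_2}$. It passes to the limit by \eqref{Pbound} with $\kappa=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Let $\mathcal X$ be the set of nonnegative continuous functions on $\cD$ which are plurisubharmonic in $\D$ and equal to $u$ on $\{y=0\}$. For fixed $w$, the boundary of the ball $\{|z|^2\leq\re w\}$ consists of points $x\in\HH^n$ with $|x|=\rho$. By the maximum principle on these balls, every $U\in\mathcal X$ satisfies
\begin{equation}\label{Udecay}
U\leq C(1+\rho)^{2s-Q},\qquad f(U)\leq C(1+\rho)^{-Q-2s},\qquad f'(U)\leq C(1+\rho)^{-4s},
\end{equation}
with $C$ independent of $U$. We look for a solution in $\mathcal X$ of
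\begin{equation}\label{ext}
U=\mathcal TU:=\frac1{\Gamma(s)}\int_0^\infty r^{s-1}P_rf(U)\,dr .
\end{equation}
Apply \eqref{Pbound} with $\kappa=0$ for $r\leq1$ and with some $\kappa\in(2s,Q)$ for $r\geq1$. Since $s>1$, the integral converges uniformly together with its derivatives $Z_j,\partial_t,\partial_y$, and the bounds do not depend on $U\in\mathcal X$. As $f$ is convex and increasing, $f(U)$ is plurisubharmonic, and so is $\mathcal TU$ by Lemma \ref{inter}. The boundary value of $\mathcal TU$ is $Kf(u)=u$. Thus $\mathcal T$ maps $\mathcal X$ into itself, and it preserves the order.

Since $P_r'$ involves only boundary values, we may define
\[
U_0=\frac1{\Gamma(s)}\int_0^\infty r^{s-1}P_r'f(u)\,dr>0 .
\]
By \eqref{hsub} and \eqref{trans}, each function $h_r(x'^{-1}x,y)$ is plurisubharmonic. Hence $U_0\in\mathcal X$. Also $\mathcal TU_0\geq U_0$, because $P_r''$ is positive. The sequence $\mathcal T^jU_0$ is therefore increasing. It is locally equicontinuous and obeys \eqref{Udecay}, so it converges uniformly to a positive solution $U\in\mathcal X$ of \eqref{ext}. By the bounds above, $U\in C^1(\cD)$ and $Z_jU,\partial_tU,\partial_yU$ are bounded.

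Finally, $G_r=P_rf(U)$ is positive, smooth and plurisubharmonic. Lemmas \ref{comm} and \ref{Pest} give $n\partial_yG_r\leq\partial_rG_r$. Since $r^{s-1}G_r\to0$ as $r\to0$ and as $r\to\infty$,
\[
n\partial_yU\leq\frac1{\Gamma(s)}\int_0^\infty r^{s-1}\partial_rG_r\,dr=-\frac1{\Gamma(s-1)}\int_0^\infty r^{s-2}G_r\,dr<0 .\qedhere
\]
\end{proof}

\section{An integral inequality on the Siegel domain}

Theorem \ref{thm4} comes from an inequality for the heat flows at a fixed time.

\begin{lemma}\label{key}
Let $r>0$ and $\sigma\in C(\cD)\cap L^1(\D)$, with $\sigma_0=\sigma|_{y=0}\in L^1(\HH^n)$. Put $\Phi_r=e^{rB}\sigma$. Then
\begin{equation}\label{keyineq}
I(\sigma):=\int_{\HH^n}\bar\sigma_0\,e^{rL}\sigma_0-2\re\int_{\HH^n}\bar\sigma_0\,\Phi_r-2\re\int_\D\bar\sigma\,\partial_y\Phi_r\geq0 .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{Best} and the boundedness of the heat kernel, $I$ is continuous on $L^1(dx\otimes(dy+\delta_0))$. By the uniqueness theorem for the Laplace transform, the functions $e^{-\beta y}$, $\beta>0$, span a dense subspace of $L^1(dy+\delta_0)$. So it suffices to consider finite sums
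\[
\sigma=\sum_k\phi_k(x)e^{-\beta_ky},\qquad \phi_k\in\mathcal S(\HH^n),\quad\beta_k>0 .
\]
For these, an integration by parts in $y$ gives
\begin{equation}\label{I2}
I(\sigma)=\int_{\HH^n}\bar\sigma_0\,e^{rL}\sigma_0+2\re\int_\D\Phi_r\,\partial_y\bar\sigma .
\end{equation}

Take the unitary Fourier transform in $t$, so that $\partial_t$ becomes $i\lambda$. Then $B-L$, which commutes with $L$, becomes $y\partial_y^2+\partial_y-\lambda^2y-\lambda$. Set
\[
\tau=\frac{\sinh r\lambda}{\lambda},\qquad a_k=\cosh r\lambda+\beta_k\tau>1,\qquad b_k=\frac{\partial_ra_k}{a_k}>0 .
\]
We have $\partial_rb_k=\lambda^2-b_k^2$, and $a_k=1$, $b_k=\beta_k$ at $r=0$. It follows that
\[
\widehat{\Phi_r}=\sum_k\widehat{e^{rL}\phi_k}\;\frac{e^{-r\lambda}}{a_k}\,e^{-b_ky},
\]
because the right side defines a Schwartz solution of the Cauchy problem. A direct computation gives
\begin{gather*}
\tau a_k(b_k+\beta_l)=a_ka_l-1,\\
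a_ka_l-1-\tau(\beta_k+\beta_l)e^{-r\lambda}=\tau^2(\beta_k+\lambda)(\beta_l+\lambda).
\end{gather*}
Let $\psi_k=\widehat{e^{rL/2}\phi_k}$. We integrate in $y$ in \eqref{I2} and use that $e^{rL/2}$ is self-adjoint and commutes with multipliers in $\lambda$. This yields
\begin{align*}
I(\sigma)&=\int_{\C^n\times\R}\sum_{k,l}\Big(1-\frac{\tau(\beta_k+\beta_l)e^{-r\lambda}}{a_ka_l-1}\Big)\psi_k\bar\psi_l\,dz\,d\lambda\\
&=\int_{\C^n\times\R}\tau^2\sum_{k,l}\frac{(\beta_k+\lambda)(\beta_l+\lambda)}{a_ka_l-1}\,\psi_k\bar\psi_l\,dz\,d\lambda\\
&=\int_{\C^n\times\R}\tau^2\sum_{j=1}^\infty\Big|\sum_k(\beta_k+\lambda)a_k^{-j}\psi_k\Big|^2dz\,d\lambda\geq0 .\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm4}]
Let $\sigma=V\Phi$ and $d=Q+2$. By \eqref{Udecay}, $|\sigma|\leq C(1+\rho)^{-\nu}$ with $\nu=4s-1>2s$. In particular, the integral in \eqref{lin} converges absolutely. If such a bound holds with some $\nu>2s$, $\nu\neq d$, then \eqref{lin}, \eqref{conv} and \eqref{Udecay} improve the exponent to $2s+\min(\nu,d)$. Should $\nu=d$ occur, we first lower $\nu$ slightly. After finitely many steps,
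\[
|\sigma|\leq C(1+\rho)^{-d-2s},\qquad|\Phi|\leq C(1+\rho)^{2s-d}.
\]
So $\sigma$ and $\sigma_0$ are bounded and integrable. By \eqref{Best} and $s>1$, we may differentiate \eqref{lin} in $y$ under the integral, and $\partial_y\Phi$ is bounded and continuous.

Multiply \eqref{keyineq} by $r^{s-1}/\Gamma(s)$ and integrate in $r$. All integrals converge absolutely, and we obtain
\[
\int_{\HH^n}\bar\sigma_0K\sigma_0\geq2\int_{\HH^n}V|\Phi|^2+\int_\D V\,\partial_y|\Phi|^2=\int_{\HH^n}V|\Phi|^2-\int_\D(\partial_yV)|\Phi|^2 .
\]
Since $\partial_yV=f''(U)\partial_yU<0$, this is \eqref{main}.

Now let $\Phi\not\equiv0$. The function $\varphi=K\sigma_0$ belongs to $\dot S^s$, and $E:=\|(-L)^{s/2}\varphi\|_2^2=\int\bar\sigma_0K\sigma_0$. By \eqref{main}, $\int_{\HH^n}V|\Phi|^2<E$. Therefore
\[
E=\int_{\HH^n}V\varphi\bar\Phi\leq\frac12\int_{\HH^n}V|\varphi|^2+\frac12\int_{\HH^n}V|\Phi|^2<\frac12\int_{\HH^n}f'(u)|\varphi|^2+\frac E2,
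\]
that is, $\mathcal Q(\varphi)<0$. So the linear map $\Phi\mapsto\varphi$ is injective on $\mathcal N$, and $\mathcal Q$ is negative definite on its range.
\end{proof}

\section{Symmetry and monotonicity of positive solutions}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $U$ be given by Theorem \ref{thm3}. Since $D_j=Z_j-\bar z_jD_0$, we have $DU=O(1+\rho)$ for every $D$. Differentiating \eqref{ext} and using Lemma \ref{inter}(1), we see that $DU\in\mathcal N$. By Theorem \ref{thm4}, the linear map $D\mapsto DU$ has rank at most $k$. As $\re D_0U=\partial_yU<0$, its kernel does not contain $D_0$. In particular $k\geq1$.

Regarded as a space of directions in the coordinates $(z,w)$, the kernel is thus a graph over a subspace of $\C^n$ of dimension at least $n+1-k$. So it contains
\[
\{(v,\,2\bar a\cdot v):\ v\in E\}
\]
for some $a\in\C^n$ and some subspace $E\subset\C^n$ of dimension $n+1-k$. Compose $U$ with the translation \eqref{trans} and with a unitary rotation. We may then assume that $a=0$ and $E=\{z'=0\}$. Since $U$ is real and $\cD$ is convex in $\C^{n+1}$, $U$ depends only on $(z',w)$. In the variables $(z,t,y)$ this gives
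\begin{equation}\label{radial}
u(z',z'',t)=U\big((z',0),\,t,\,|z''|^2\big).
\end{equation}
The first assertion follows, because $\partial_yU<0$.

Let $k=1$, so that $u$ is cylindrical. We move planes in the variable $t$, in the integral form of \cite{CLO}. On cylindrical functions, $L=\frac14\Delta_z+|z|^2\partial_t^2$. The heat kernel of the latter operator is
\[
(\pi r)^{-n}e^{-|z-\tilde z|^2/r}\ \mathbb E\Big[(4\pi\Sigma)^{-1/2}e^{-(t-\tilde t)^2/4\Sigma}\Big],\qquad\Sigma=\int_0^r|b_\theta|^2d\theta,
\]
where $b$ is the Brownian bridge from $z$ to $\tilde z$ associated with $\frac14\Delta_z$. Hence $K$ acts on cylindrical functions through a kernel $g(z,\tilde z,t-\tilde t)>0$ which, for $z\ne\tilde z$, is a strictly decreasing function of $|t-\tilde t|$. Put $u_c(z,t)=u(z,2c-t)$. For $t>c$,
\begin{equation}\label{mp}
u-u_c=\int_{\{\tilde t>c\}}\big[g(z,\tilde z,t-\tilde t)-g(z,\tilde z,t+\tilde t-2c)\big]\big(f(u)-f(u_c)\big)\,d\tilde z\,d\tilde t,
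\end{equation}
and the bracket is positive. Let $E_c=\{t>c,\ u>u_c\}$ and $\omega=(u-u_c)\mathbf 1_{E_c}$. By \eqref{mp} and the convexity of $f$, $\omega\leq K(f'(u)\omega)$. Therefore
\[
\|\omega\|_{p+1}\leq C\|f'(u)\|_{L^{Q/2s}(E_c)}\|\omega\|_{p+1},
\]
and $E_c$ is empty whenever $\|f'(u)\|_{L^{Q/2s}(E_c)}$ is small. As $f'(u)\in L^{Q/2s}$, this is the case for large $c$.

Let $c_0$ be the infimum of those $c$ for which $E_{c'}$ is empty for all $c'\geq c$. It is finite, since $u>0$ and $u_c\to0$ pointwise as $c\to-\infty$. Suppose $u\not\equiv u_{c_0}$. Then $u<u_{c_0}$ in $\{t>c_0\}$ by \eqref{mp}, so $\mathbf 1_{E_c}\to0$ almost everywhere as $c\to c_0$. Hence $E_c$ is empty for $c$ near $c_0$, which contradicts the choice of $c_0$. Thus $u\equiv u_{c_0}$. For $c>c_0$ we cannot have $u\equiv u_c$, as $u$ would be periodic in $t$. So $u<u_c$ in $\{t>c\}$ by \eqref{mp}, which is the strict monotonicity. A translation in $t$ makes $c_0=0$.
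\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Extremals exist by Lemma \ref{exist}. Normalize an extremal $u$ so that $u=KF$ with $F=|u|^{p-1}u$. Then $F$ gives equality in the dual inequality $\int\bar FKF\leq S^{-1}\|F\|_{(p+1)/p}^2$. The kernel of $K$ is strictly positive, so $F$ has constant phase, and we may assume $u>0$. By Lemma \ref{decay}, $u$ solves \eqref{eq} with $f(u)=u^p$. The second variation of the Sobolev quotient gives $\mathcal Q(\varphi)\geq0$ whenever $\int u^p\varphi=0$. So the Morse index is at most one, and (1) follows from Theorem \ref{thm2}. By the proof of that theorem, the translated extension $U$ depends only on $w$, and $\mathcal N=\C\,D_0U$.

We turn to (2). We have $\varphi=K(pu^{p-1}\varphi)$ with $u^{p-1}\leq C(1+|x|)^{-4s}$. Iterating first the $L^q$ bounds for $K$ and then \eqref{conv}, we find that $\varphi$ is continuous and $|\varphi|\leq C(1+|x|)^{2s-Q}$.

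Call a function in $C_0(\cD)$ \emph{$z$-harmonic} if it is harmonic on each ball $\{|z|^2<\re w\}$, $w$ fixed. We claim that every function in $C_0(\HH^n)$ has a unique $z$-harmonic extension, and that $P_r$ preserves harmonicity on these balls. By the Stone--Weierstrass theorem, the products of a polynomial in $(z,\bar z)$ with a function $\chi(w)$, $\chi\in C_c^\infty$, span a dense subspace of $C_0(\HH^n)$. Writing the polynomial as $\sum|z|^{2j}H_j$ with $H_j$ harmonic, we obtain the extension $\chi(w)\sum(\re w)^jH_j\in C_c^\infty(\cD)$. It is annihilated by $\sum_{j\geq1}\bar D_jD_j$, and so is its image under $P_r$, by Lemma \ref{inter}(2). The claim follows by the maximum principle and uniform approximation.

Let $\tilde\varphi$ be the $z$-harmonic extension of $\varphi$. Since $V$ depends only on $w$, the product $V\tilde\varphi$ is $z$-harmonic too. Hence
\[
\tilde\varphi=\frac1{\Gamma(s)}\int_0^\infty r^{s-1}P_r(V\tilde\varphi)\,dr,
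\]
because both sides are harmonic on the balls and have the boundary value $\varphi$. By \eqref{Pbound}, $\tilde\varphi\in C^1(\cD)$ and $D_j\tilde\varphi=O(1+\rho)$. For $j\geq1$ we have $D_jV=0$, so Lemma \ref{inter}(1) gives $D_j\tilde\varphi\in\mathcal N$. Thus $D_j\tilde\varphi=c_jD_0U$ with constants $c_j$, and the real function
\[
\tilde\varphi-2\re\big(c\cdot z\,D_0U\big)
\]
depends only on $w$. By \eqref{trans}, the subtracted term is the derivative of $U$ along the left translations by $(\varepsilon\bar c,0)$.

It remains to consider a cylindrical solution $\varphi$, which is bounded. Its part which is odd in $t$ is again a solution, so let $\varphi$ be odd. The function $\psi=-\partial_tu$ is another bounded odd solution, and both are $O((1+|x|)^{2s-Q})$ by \eqref{conv}. On $\{t>0\}$ they are fixed by $K^-V$, where $K^-$ has the positive symmetric kernel in \eqref{mp} with $c=0$. There $\psi\geq0$ by (1), and hence $\psi>0$. Choose $b\in\R$ so that $\eta=\varphi-b\psi$ satisfies $\int_{\{t>0\}}V\psi\eta=0$. The two sides of $|\eta|\leq K^-(V|\eta|)$ have the same integral against $V\psi$, so they are equal. This forces $\eta$ to have one sign on $\{t>0\}$, and therefore $\eta=0$.
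\end{proof}

\section{Appendix}

We prove the two auxiliary facts used above. The first follows the existence proof in \cite[Section 4.2]{FL}.

\begin{lemma}\label{exist}
The best constant in \eqref{sob} is attained.
\end{lemma}

\begin{proof}
We use the refined inequality of Bahouri and Gallagher, in the form stated in \cite[Section 4.2]{FL}:
\[
\|u\|_{p+1}\leq C\|(-L)^{s/2}u\|_2^{1-2s/Q}\Big(\sup_{r>0}r^{(Q-2s)/4}\|e^{rL}u\|_\infty\Big)^{2s/Q}.
\]
Let $u_j$ be a minimizing sequence with $\|u_j\|_{p+1}=1$. After dilations and left translations, $|e^Lu_j(0)|\geq c>0$. So a subsequence converges weakly in $\dot S^s$ to some $u\neq0$. The kernel of $(-L)^{-s/2}$ is the sum of a function with arbitrarily small $L^1$ norm and a function in $L^2$. Hence $u_j\to u$ in $L^2_{\rm loc}$, and we may assume convergence almost everywhere. Let $m=\int|u|^{p+1}\in(0,1]$ and $\theta=2/(p+1)<1$. By the Brezis--Lieb lemma,
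\[
S\geq\|(-L)^{s/2}u\|_2^2+S(1-m)^\theta\geq S\big(m^\theta+(1-m)^\theta\big).
\]
Thus $m=1$ and $u$ is an extremal.
\end{proof}

\begin{lemma}\label{decay}
If $0\leq u\in L^{p+1}$ and $u=Ku^p$, then $u$ is continuous and $u\leq C(1+|x|)^{2s-Q}$.
\end{lemma}

\begin{proof}
Fix $Q/p<\mu<Q-2s$ and $q>pQ/2s$. Let $\Omega_0=\{|x|<1\}$ and $\Omega_j=\{2^{j-1}\leq|x|<2^j\}$, and set
\[
\|\phi\|_*=\sup_{j\geq0}2^{j(\mu-Q/q)}\|\phi\|_{L^q(\Omega_j)} .
\]
We claim that $\|K(W\phi)\|_*\leq C\|W\|_{Q/2s}\|\phi\|_*$. On $\Omega_j$, the contribution of the sets $\Omega_k$ with $|k-j|\leq1$ is estimated by H\"older's inequality and the $L^q$ bounds for $K$. If $|k-j|\geq2$, the kernel is at most $C2^{(2s-Q)\max(j,k)}$, while
\[
\int_{\Omega_k}|W\phi|\leq C2^{k(Q-2s-\mu)}\|W\|_{Q/2s}\|\phi\|_* .
\]
The sum over these $k$ is at most $C2^{-j\mu}\|W\|_{Q/2s}\|\phi\|_*$, which proves the claim.

Write $u^{p-1}=W_1+W_2$, where $W_2=u^{p-1}\mathbf 1_{\{|x|\leq R,\,u\leq R\}}$. For large $R$, the map $\phi\mapsto K(W_1\phi)$ is a contraction both in $L^{p+1}$ and in the norm $\|\cdot\|_*$. Since $K(W_2u)\leq C(1+|x|)^{2s-Q}$, the Neumann series for $u=K(W_1u)+K(W_2u)$ shows that $\|u\|_*<\infty$.

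Now split $u=Ku^p$ on $\Omega_j$ in the same way. As $q/p>Q/2s$, H\"older's inequality bounds the terms with $|k-j|\leq1$ by $C2^{j(2s-p\mu)}$. The other terms are bounded by $C2^{j(2s-Q)}\sum_k2^{k(Q-p\mu)}$. Since $p\mu>Q$, the decay follows. Then $u^p\in L^1\cap L^\infty$, so $u=Ku^p$ is continuous.
\end{proof}

\end{document}
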